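\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}
\hypersetup{hidelinks}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\numberwithin{equation}{section}
\title[Ricci pinching and PIC1]{Ricci pinching on complete weakly PIC1 manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
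\begin{abstract}
We show that Hamilton's Ricci pinching conjecture extends to weakly PIC1
manifolds of dimension at least five: a complete such manifold with
pinched Ricci curvature is compact or flat. No curvature bound or volume
growth is assumed. In these dimensions this replaces the pinching of the
full curvature tensor in the theorem of Deruelle, Lee, Schulze, Simon,
and Topping \cite{DLSST} by pinching of the Ricci tensor. The contracted
Bianchi identity first gives quadratic decay of the average scalar
curvature. A Harnack inequality on short time intervals and a two-convex
function whose Hessian dominates the Ricci tensor then give an immortal
Ricci flow with curvature at most $C/t$.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Hamilton conjectured that a complete noncompact three-manifold is flat
if its Ricci eigenvalues are nonnegative and uniformly comparable at
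each point. After earlier work of Chen and Zhu \cite{CZ}, this was proved
by Lott \cite{Lott}, Deruelle--Schulze--Simon \cite{DSS}, and
Lee--Topping \cite{LT3}. Ni \cite[Remark~3.1]{Ni} proposed a version in
higher dimensions, where one can only hope for Ricci flatness. For
K\"ahler manifolds it was proved by Yin \cite{YinK} under nonnegative
bisectional curvature and by Deng and Ji \cite{DJ} in general. For
Riemannian manifolds, Yin \cite{YinR} found counterexamples in every
dimension $n\geq4$.

Some further hypothesis is therefore needed. The natural one is weakly
PIC1, since in dimension three it is just $\Ric\geq0$. The pinching
theorems for this condition in \cite{LT,DSS2,DLSST} assume that
$\Rm-\varepsilon R\,\cI$ is weakly PIC1, where $\cI$ is the curvature
tensor of the unit sphere; see also \cite{CLP} for Euclidean volume
growth. The strongest of them, \cite[Theorem~1.3]{DLSST}, needs no other
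assumption. We prove that Hamilton's original pinching condition is
enough.

\begin{theorem}\label{thm:main}
Let $(M^n,g)$ be a connected complete weakly PIC1 manifold of dimension
$n\geq5$. Suppose that for some $\varepsilon>0$,
\begin{equation}\label{eq:pinching}
 \Ric\geq\varepsilon Rg\qquad\text{on }M.
\end{equation}
Then $M$ is compact or flat.
\end{theorem}

Here $R$ is the scalar curvature, and weakly PIC1 is defined in
\eqref{eq:pic1}. The condition allows negative sectional curvatures. It
holds if the curvature operator is two-nonnegative, or if the complex
sectional curvature is nonnegative. The curvature tensor of
$S^2\times S^{n-2}$ satisfies our hypotheses but not those of
\cite[Theorem~1.3]{DLSST}. We do not settle the case $n=4$; see
Remark~\ref{rem:dimension}.

The first step is the estimate
\begin{equation}\label{eq:average}
 \int_{B(x,r)}R\,d\mu\leq\frac{\Lambda}{r^2}|B(x,r)|
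 \qquad(x\in M,\ r>0)
\end{equation}
for noncompact $M$. We obtain it in Proposition~\ref{prop:average} by
pairing the Einstein tensor with the Hessian of a distance function.

The main difficulty is to pass from \eqref{eq:average} to a Ricci flow
with
\begin{equation}\label{eq:typeIII}
 |\Rm|\leq C_0/t\qquad(0<t<\infty).
\end{equation}
Unlike the pinching in \cite{LT}, condition \eqref{eq:pinching} is not
preserved by the flow. Under nonnegative complex sectional curvature,
Chan and Lee \cite{CL} derived long-time existence, noncollapsing, and a
gap theorem from average curvature decay, and we follow the same order.
Under weakly PIC1, however, Brendle's Harnack inequality \cite{BrH} is
not available, and there is no general short-time existence theorem.

We prove \eqref{eq:typeIII} as an a priori estimate for local flows on
$[0,1]$. Proposition~\ref{prop:harnack} is a Harnack inequality on time
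intervals slightly shorter than $Q^{-1/2}$, where $Q$ bounds the
curvature. It shows that large curvature destroys volume faster than
\eqref{eq:average} permits, so that $|\Rm|\leq C(1-t)^{-\beta}$ with
$\beta<2$. To reach $t=1$, we construct in
Proposition~\ref{prop:potential} a function whose Hessian dominates the
Ricci tensor on two-planes. This uses a Riemannian form of the heat
deformation and parallel kernel argument of Ni and Tam \cite{NT}, which
Yin \cite{YinK} applied to Lipschitz plurisubharmonic functions in the
K\"ahler pinching problem.

Finally, \eqref{eq:typeIII} gives the universal cover Euclidean volume
growth. A second use of \eqref{eq:pinching} then shows that $tR\to0$
along the flow. By \cite[Theorem~1.9]{DLSST}, this is possible only if
$M$ is flat.

Section~\ref{sec:prelim} collects the tools, and
Section~\ref{sec:average} proves \eqref{eq:average}. The a priori
estimate occupies Sections~\ref{sec:interior} and \ref{sec:final}.
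Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.

\section{Curvature and Ricci flow preliminaries}\label{sec:prelim}

\subsection{Conventions}
Throughout, $n\geq4$. We write $d\mu$ for the Riemannian measure and
$|A|$ for the volume of a set $A$. A subscript $t$ refers to a metric
$g(t)$. In an orthonormal frame, $R_{ijij}$ is a sectional curvature.
All tensors, including the metric $\ip\cdot\cdot$, are extended complex
multilinearly. A complex vector $W$ is null if $\ip WW=0$. A curvature
tensor is \emph{weakly PIC1} if
\begin{equation}\label{eq:pic1}
 \Rm(V,W,\bar V,\bar W)\geq0
 \quad\text{whenever }\ip WW=\ip VW=0.
\end{equation}
A symmetric two-tensor $h$ is \emph{two-nonnegative} if its trace
$\tr_\Pi h$ on every real two-plane $\Pi$ is nonnegative. A function is
\emph{two-convex} if its Hessian is two-nonnegative. We put
\[
 R_v=\Rm(v,\cdot,v,\cdot),\qquad G=\tfrac12Rg-\Ric,\qquad
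 (\Rm*h)_{ij}=R_{ipjq}h_{pq}.
\]

\begin{lemma}\label{lem:algebra}
If $\Rm$ is weakly PIC1 and $v$ is a real unit vector, then $R_v$ is
two-nonnegative on $v^\perp$, and
\begin{equation}\label{eq:jacobi}
 -\Ric(v,v)g\leq R_v\leq\Ric(v,v)g.
\end{equation}
Moreover $\Ric\geq0$, $G\geq0$, $|\Rm|\leq C_nR$, and
$2|\Ric|^2\leq R^2$.
\end{lemma}
\begin{proof}
For the first assertion take $V=v$ and $W=e_1+\ii e_2$ in
\eqref{eq:pic1}. Since $v^\perp$ has dimension at least three, the trace
of $R_v$ then bounds the modulus of each eigenvalue. This is
\eqref{eq:jacobi}, and it gives $\Ric\geq0$ and $|\Rm|\leq C_nR$. In a
basis of $v^\perp$ we have $2G(v,v)=\sum_i\sum_{j\ne i}R_{ijij}$, and
each inner sum is nonnegative. Hence $0\leq\Ric\leq\frac12Rg$, which
gives the last inequality.
\end{proof}

Along a Ricci flow, let $D_t$ be the time derivative in Uhlenbeck's
moving frame, and put $\Box=D_t-\Delta$. The tensors $\Ric$,
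$g+2(t-t_0)\Ric$, and $\nabla^2u$ with $\Box u=0$ all solve
\begin{equation}\label{eq:lich}
 \Box h=2\Rm*h.
\end{equation}

\subsection{Local flows}
We use three known facts about possibly incomplete flows.
\begin{enumerate}
\item[(F1)] If $B_0(x,r)$ is relatively compact and $|\Rm|\leq a/t$ on
it, then $B_t(x,r-C_n\sqrt{at})\subset B_0(x,r)$
\cite[Corollary~3.3]{ST1}.
\item[(F2)] If $|\Rm_h|\leq\varrho^{-2}$ on a manifold $N$, then on
$\{x:B_h(x,\varrho)\Subset N\}$ there is a Ricci flow starting from $h$,
defined for $0\leq t\leq c_n\varrho^2$, with $|\Rm|\leq C_n\varrho^{-2}$.
This is Shi's theorem applied to Hochard's conformal completion; see
\cite{Hochard,ST2,LT3}.
\item[(F3)] Suppose that $B_0(x,2L)$ is relatively compact, $g(0)$ is
weakly PIC1, and $|\Rm|\leq a/t$ for $0<t\leq1$. Then $\Rm+\eta\,\cI$ is
weakly PIC1 on $B_0(x,L)\times[0,1]$, where $\eta\to0$ as $L\to\infty$
with $n,a$ fixed.
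\end{enumerate}
For (F3), the least $\ell\geq0$ with $\Rm+\ell\,\cI$ weakly PIC1
satisfies $\Box\ell\leq R\ell+C_n\ell^2$ in the barrier sense
\cite[Proposition~2.2]{BCRW}, and the local maximum principle
\cite[Theorem~1.1]{LeeTam} applies after rescaling.

We also need the following result.

\begin{theorem}[{\cite[Theorem~1.9]{DLSST}}]\label{thm:DLSST}
Let $g(t)$, $0\leq t<\infty$, be a complete Ricci flow of dimension at
least three with $\Ric\geq0$ and \eqref{eq:typeIII}. If
$\Ric_{g(0)}(p)>0$, then $\liminf_{t\to\infty}tR(p,t)>0$.
\end{theorem}

\subsection{Limits of collapsing flows}
Our flows may collapse, so we take limits of local covers, as in
\cite{LottG}. Fix a nonprincipal ultrafilter. Limits in $i$ and the words
``almost all $i$'' refer to it.

Let $(N_i,g_i(t),x_i)$ be pointed Ricci flows on an open interval $I$.
Assume that for every compact $J\subset I$ there is $K_J$ with the
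following property. For all $r,\eta>0$ and almost all $i$, the balls
$B_t(x_i,r)$, $t\in J$, are relatively compact, and on them
$|\Rm|\leq K_J$ and $\Rm+\eta\,\cI$ is weakly PIC1. The pointed limit
$(X,d_t)$ is a proper geodesic space. We call it a \emph{limit flow}.

Let $y=(y_i)\in X$, and pull back $g_i(t)$ by the exponential map at
$y_i$ of a fixed time. By Shi's estimates the pullbacks converge smoothly
to a weakly PIC1 Ricci flow on a Euclidean ball. The exponential maps
converge to an open map of this ball into $X$, which we call a chart.
Tensors, planes, and pointwise calculations on $X$ always refer to
charts. A smooth function on $X$ is a limit of functions on $N_i$ with
locally uniform bounds on all derivatives. Geodesics in $X$ are limits
of geodesics in $N_i$.

Comparison estimates pass from $N_i$ to $X$. In particular, suppose that
$|\Rm|\leq q^2$ at time $t$, with $q\geq1$, and put
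$\rho=(1+d_t(x,\cdot)^2)^{1/2}$. Then \cite[Lemma~8.3]{Perelman} gives
\begin{equation}\label{eq:rho}
 -C_nq\leq\partial_td_t\leq0,\qquad |\nabla\rho|\leq1,\qquad
 \Box\rho\geq-C_nq,
\end{equation}
the last two in the sense of smooth upper barriers. Riemannian
convolution \cite{GW} of $\rho$ at one time gives a smooth proper
function $\varphi\geq1$ whose gradient and Hessian are bounded on compact
time intervals. With these barriers, the maximum principle for
quantities of exponential growth holds as on a complete manifold of
bounded curvature. The heat equation on $X$ with data of exponential
growth is solved by taking limits of Dirichlet problems on $N_i$. By
\eqref{eq:rho}, a bound $Ce^{\kappa\rho}$ for the data persists with the
same $\kappa$.

\section{Average decay of the scalar curvature}\label{sec:average}

In this section $M$ is noncompact and satisfies the hypotheses of
Theorem~\ref{thm:main}. Constants depend only on $n$, $\varepsilon$, and
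their subscripts. Put $m(A)=\int_AR\,d\mu$.

\begin{lemma}\label{lem:pairing}
Let $\nu$ be a unit vector, and let $D$ be a two-nonnegative symmetric
tensor on $\nu^\perp$. Then $\ip GD\geq0$. If
$G(\nu,\nu)\leq\varepsilon R$, then $\ip GD\geq\varepsilon R\tr D$.
\end{lemma}
\begin{proof}
Diagonalize $D$, with eigenvalues $D_1\leq\dots\leq D_{n-1}$. Since
$n\geq5$,
\begin{equation}\label{eq:five}
 \sum_{j=2}^{n-1}G_{jj}\geq\frac{n-2}2R-R\geq\frac R2\geq G_{11}.
\end{equation}
As $G\geq0$ and $D_j\geq|D_1|$ for $j\geq2$, we get $\ip GD\geq0$. Next,
$\sum_{j=1}^{n-1}\Ric_{jj}=R/2+G(\nu,\nu)$ and $\tr D-D_j\geq0$. Therefore
\begin{align*}
 \ip GD&=\sum_j\Ric_{jj}(\tr D-D_j)-G(\nu,\nu)\tr D\\
 &\geq\bigl((n-2)\varepsilon R-G(\nu,\nu)\bigr)\tr D.\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{lem:ball}
Let $d=d(p,\cdot)$, let $A(r)$ be the area of $\{d=r\}$ off the cut
locus, and let $d(x)=10$. If $u$ is smooth and $|u-d|\leq\delta\leq1$ on
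$B(x,2)$, then
\begin{equation}\label{eq:ball}
\begin{split}
 m(B(x,1))\leq{}&C\delta\,m(B(x,2))
   +C\int_{B(x,2)}\Ric(\nabla u,\nabla u)\,d\mu\\
  &+C_\delta\bigl(A(8)-(2/3)^{n-1}A(12)\bigr).
\end{split}
\end{equation}
\end{lemma}
\begin{proof}
Off the cut locus, put $\nu=\nabla d$ and
$D=d^{-1}(g-\nu\otimes\nu)-\nabla^2d$. Along geodesics from $p$, the
Riccati equation reads
\begin{equation}\label{eq:riccati}
 (d^2D)'=d^2(D^2+R_\nu).
\end{equation}
Thus $D$ is two-nonnegative on $\nu^\perp$. Since $d$ is locally
semiconcave, the singular part of its distributional Hessian is
nonpositive. As $G\geq0$ and $\operatorname{div}G=0$, every Lipschitz
$\psi\geq0$ supported in $B(x,2)$ satisfies
\begin{equation}\label{eq:test}
 0\leq\int\psi\ip GD\leq C\int\psi R+\int G(\nu,\nabla\psi).
\end{equation}
Let $\phi$ be a cutoff on $B(x,2)$, equal to one on $B(x,1)$, with
$|\nabla\phi|\leq2$. Taking $\psi=\phi$ gives
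\begin{equation}\label{eq:first}
 \int\phi\ip GD\leq Cm(B(x,2)).
\end{equation}
Taking $\psi=\phi(u-d+\delta)$ gives
$\int\phi\,G(\nu,\nu-\nabla u)\leq C\delta\,m(B(x,2))$. By
Cauchy--Schwarz and $G\leq\Ric/(2\varepsilon)$,
\begin{equation}\label{eq:second}
 \int\phi\,G(\nu,\nu)\leq C\delta\,m(B(x,2))
   +C\int\phi\Ric(\nabla u,\nabla u).
\end{equation}

Divide $B(x,1)$ into three sets. On the first,
$G(\nu,\nu)>\varepsilon R$, and \eqref{eq:second} bounds its $m$-measure.
On the second, $G(\nu,\nu)\leq\varepsilon R$ and $\tr D>1/\delta$. Its
$m$-measure is at most $C\delta\,m(B(x,2))$, by Lemma~\ref{lem:pairing}
and \eqref{eq:first}. On the remaining set $E$, the function
$z=d^2\tr D$ is at most $121/\delta$.

Fix a geodesic from $p$, and let $J$ be the polar Jacobian along it,
extended by zero after the cut point. Before the cut point,
\[
 z'\geq d^2\Ric(\nu,\nu),\qquad \bigl(\log(J/d^{n-1})\bigr)'=-z/d^2.
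\]
Let $z_*=z(11)$ if the geodesic minimizes beyond length $12$, and
$z_*=\infty$ otherwise. The integral of $\Ric(\nu,\nu)J$ over the part of
the geodesic in $E$ is at most $CJ(8)\min\{z_*,121/\delta\}$. Also
\[
 J(8)-(2/3)^{n-1}J(12)\geq J(8)(1-e^{-z_*/144}).
\]
Integrate over the initial directions and use
$\varepsilon R\leq\Ric(\nu,\nu)$. This bounds $m(E)$ by the last term of
\eqref{eq:ball}.
\end{proof}

\begin{proposition}\label{prop:average}
Estimate \eqref{eq:average} holds with $\Lambda=\Lambda(n,\varepsilon)$.
If $M$ has Euclidean volume growth, then for each $p\in M$,
\begin{equation}\label{eq:little-o}
 m(B(p,r))=o(r^{n-2})\qquad(r\to\infty).
\end{equation}
\end{proposition}
\begin{proof}
Given $x$, choose $p$ with $d(p,x)=10$. Let $u_s$ be the heat evolution
of $d$ for the fixed metric $g$. Since $\Ric\geq0$, we have
$|\nabla u_s|\leq1$ and $|u_s-d|\leq\sqrt{2ns}$. Bochner's formula gives
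\[
 (\partial_s-\Delta)|\nabla u_s|^2\leq-2\Ric(\nabla u_s,\nabla u_s).
\]
Integrate this over $0<s<\delta^2/(2n)$ against a cutoff on $B(x,4)$ with
bounded Laplacian \cite[Theorem~6.33]{CC}. For some such $s$, the Ricci
integral in \eqref{eq:ball} with $u=u_s$ is at most $C_\delta|B(x,1)|$.
Volume comparison gives $A(8)\leq C|B(x,1)|$. After rescaling we obtain,
for all $x$ and $r$,
\begin{equation}\label{eq:absorb}
 m(B(x,r))\leq C\delta\,m(B(x,2r))+C_\delta r^{-2}|B(x,r)|.
\end{equation}
Fix a ball $B$, and let $K$ be the supremum of $r^2m(B(x,r))$ over all
balls with $B(x,4r)\subset B$. It is finite. Cover $B(x,2r)$ by $C_n$
balls of radius $r/2$ centered in it. Then \eqref{eq:absorb} gives
$K\leq C\delta K+C_\delta|B|$. A small choice of $\delta$ and volume
doubling prove \eqref{eq:average}.

Now assume Euclidean volume growth, fix $p$, and consider $r^{-2}g$ as
$r\to\infty$. The last term of \eqref{eq:ball} tends to zero, because
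$A(r)/r^{n-1}$ converges for the metric $g$. The annuli $\{5<d<15\}$ are
almost volume cones. By \cite[Section~4]{CC}, they carry functions $w$
with $\Delta w=2n$ such that $w-d^2\to0$ uniformly and in $W^{1,2}$.
Since
\[
 \Delta(|\nabla w|^2-4w)\geq2\Ric(\nabla w,\nabla w),
\]
the same cutoffs show that the Ricci integral in \eqref{eq:ball} tends to
zero for $u=\sqrt w$. The first term is at most $C\delta\Lambda$, and
$\delta$ is arbitrary. Thus $m(B(x,1))\to0$ uniformly for $d(x)=10$.
Covering annuli by such balls and summing over scales proves
\eqref{eq:little-o}.
\end{proof}

\section{Curvature estimates before the final time}\label{sec:interior}

In this section and the next, $(M,g)$ is any complete noncompact weakly
PIC1 manifold satisfying \eqref{eq:average}. Our goal is the following
estimate.

\begin{proposition}\label{prop:apriori}
There is $C_0=C_0(n,\Lambda)\geq1$ such that for every $a>0$ there is
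$L>0$ with the following property. If $g(t)$ is a Ricci flow on
$B_g(x,L)\times[0,1]$ with $g(0)=g$ and $|\Rm|\leq a/t$, then
$|\Rm|(x,1)\leq C_0$.
\end{proposition}

Fix $a$, and take any sequence of such flows on $B_g(x_i,L_i)$ with
$L_i\to\infty$. By (F1) and (F3), it has a limit flow $X$ on $(0,1)$. We
call such limits \emph{admissible}. It suffices to bound $|\Rm|$ on
$X\times[1/2,1)$ in terms of $n$ and $\Lambda$. Unless stated otherwise,
constants below depend only on $n$ and $\Lambda$, and not on $a$.

\subsection{Loss of volume}
First consider a weakly PIC1 flow. By Lemma~\ref{lem:algebra},
\[
 \partial_t(R\,d\mu_t)=(\Delta R+2|\Ric|^2-R^2)\,d\mu_t
 \leq\Delta R\,d\mu_t.
\]
On a relatively compact ball $B=B_0(y,r)$, put
$\zeta=\chi(d_t(\cdot,\partial B)/r)$. Here $\chi$ is smooth and
nondecreasing, with $\chi=0$ on $[0,1/8]$ and $\chi=1$ on
$[1/4,\infty)$. Since $\Ric\geq0$, we have $\partial_t\zeta\leq0$ and
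$\Delta\zeta\leq C_nr^{-2}$ weakly. Hence
\begin{equation}\label{eq:mass}
 \int_B\zeta R\,d\mu_t\leq\int_BR\,d\mu_0
   +\frac{C_n}{r^2}\int_0^t\!\!\int_BR\,d\mu_s\,ds.
\end{equation}
The double integral equals $|B|_0-|B|_t$, so it is at most $|B|_0$.

For the flows in our sequence, apply the same calculation to
$R+n(n-1)\eta_i\geq0$, with $\eta_i\to0$ given by (F3). This changes
\eqref{eq:mass} only by $o(1)|B|_0$. We suppress such errors in the next
proof.

\begin{lemma}\label{lem:volume}
Let $y=(y_i)\in X$, $0<t<1$, and $0<s\leq1$. For almost all $i$,
\begin{equation}\label{eq:small-ball}
 \int_{B_t(y_i,s)}R\,d\mu_{t'}\leq Cs^{-n}|B_t(y_i,s)|_t
 \qquad(t\leq t'\leq1).
\end{equation}
Moreover, on $X$,
\begin{equation}\label{eq:inf}
 \min_{d_t(y,\cdot)\leq r}R(\cdot,t)\leq Cr^{-2}\qquad(r\geq C).
\end{equation}
\end{lemma}
\begin{proof}
Fix a large $r$. Let $\Theta(\tau)$ be the supremum of
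$\lim_i\sup_{t\leq\tau}(d_0-d_t)(y_i,z_i)$ over all sequences at bounded
distance from $x_i$ with $d_0(y_i,z_i)\leq r$. The bound $|\Rm|\leq a/t$
makes $\Theta$ continuous, with $\Theta(0)=0$.

Suppose that $\Theta(\tau)\leq r/100$. For $t\leq\tau$, the cutoff in
\eqref{eq:mass} equals one on the concentric ball of radius $r/2$. Put
$v=|B_0(y_i,r)|_0$. By \eqref{eq:average} and a covering,
\begin{equation}\label{eq:large-ball}
 \int_{B_0(y_i,10r)}R\,d\mu_t\leq Cr^{-2}v\qquad(t\leq\tau).
\end{equation}
Thus any subset of this ball loses volume at most $Cr^{-2}v$. Let
$A_1,A_2$ be the $g(0)$-balls of radius $r/1000$ about $y_i,z_i$. If $r$
is large, their volumes remain at least $cv$. Minimizing $g(t)$-geodesics
between them stay in $B_0(y_i,10r)$. The segment inequality
\cite[Theorem~2.11]{CC} and \eqref{eq:large-ball} give
\[
 \frac d{dt}\int_{A_1\times A_2}(d_0-d_t)\,d\mu_t\,d\mu_t
 \leq Crv\int_{B_0(y_i,10r)}R\,d\mu_t\leq Cv^2/r.
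\]
So at each time $t\leq\tau$, some pair in $A_1\times A_2$ has
$d_0-d_t\leq C/r$. The triangle inequality gives
$\Theta(\tau)\leq r/250+C/r\leq r/200$ for $r\geq C$. By continuity,
$\Theta(1)\leq r/100$ for all such $r$.

Hence \eqref{eq:large-ball} holds for all $t\leq1$, and
$|B_0(y_i,r)|_t\geq v/2$. This proves \eqref{eq:inf}. For
\eqref{eq:small-ball}, fix $r=C$, note that
$B_t(y_i,1)\subset B_0(y_i,r)$, and use volume comparison at time $t$.
\end{proof}

\subsection{Two pointwise estimates}
Let $S$ be an algebraic curvature tensor on $\R e_0\oplus\R^n$. Put
\[
 \cQ(S)_{abcd}=\sum_{p,q=1}^n\bigl(S_{abpq}S_{cdpq}
    +2S_{apcq}S_{bpdq}-2S_{apdq}S_{bpcq}\bigr).
\]
With this notation, $\Box\Rm=\cQ(\Rm)$. The next lemma is a variant of
the second variation arguments in \cite{BrH,Wilking}. Its point is that
the error term does not involve $V$.

\begin{lemma}\label{lem:null}
Let $\tau\in\{0,1\}$ and $\alpha\geq0$. For $V\in\CC^n$ write
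$Y=\tau e_0+V$. Suppose that
\[
 S(Y,W,\bar Y,\bar W)+\alpha|\ip VW|^2\geq0
\]
for all $V$ and all null $W\in\CC^n$. If equality holds at a pair with
$|W|=1$, then at this pair
\[
 \cQ(S)(Y,W,\bar Y,\bar W)\geq\alpha^2|\ip VW|^2
    -2\alpha\tau S(e_0,W,e_0,\bar W).
\]
\end{lemma}
\begin{proof}
Varying $V$ in the direction $\bar W$ gives
$|S(Y,W,W,\bar W)|=\alpha|\ip VW|$. Thus the first sum in $\cQ(S)$ is at
least $\alpha^2|\ip VW|^2$.

On $\CC^n\oplus\CC^n$ define
\[
 \Xi(a,b)=a\wedge W+Y\wedge b,\quad
 \ell(a,b)=\ip aW+\ip Vb,\quad c(a,b)=\ip bW,
\]
and let $L$ be the Hermitian form $S(\Xi,\bar\Xi)$. Let $\Omega$ be the
standard symplectic matrix, which pairs $a_p$ with $b_p$. For Hermitian
forms put
\[
 \{L,L'\}=\sum L_{IJ}L'_{KN}\Omega^{IK}\Omega^{JN}.
\]
The last two sums in $\cQ(S)(Y,W,\bar Y,\bar W)$ add up to $\{L,L\}$. For
a linear form $f$ we have $\{L',|f|^2\}=L'(f^\sharp,f^\sharp)$, where
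$f^\sharp$ is the $\Omega$-dual vector. In particular, the pairing of two
nonnegative forms is nonnegative. Up to sign, $c^\sharp=(W,0)$ and
$\ell^\sharp=(-V,W)$.

Vary $(V,W)$ along holomorphic curves on which $W$ stays null. This shows
that $L_1=L+\alpha|\ell|^2$ is nonnegative on $\ker c$. Also $c^\sharp$
lies in $\ker c$ and in the kernel of $L_1$. Let $L_2$ be the pullback of
$L_1$ by a projection onto $\ker c$. Then $L_2\geq0$, its kernel contains
$c^\sharp$, and $L_1-L_2=c\otimes\bar f+f\otimes\bar c$ for a linear form
$f$. Consequently $\{L_1,L_1\}=\{L_2,L_2\}\geq0$. Since
$\ell(\ell^\sharp)=0$,
\[
 \{L,L\}=\{L_1,L_1\}-2\alpha L(\ell^\sharp,\ell^\sharp).
\]
The lemma follows from $\Xi(\ell^\sharp)=\tau e_0\wedge W$.
\end{proof}

The case $\tau=0$ gives a known pinching estimate; compare
\cite[Lemma~4.2]{BCRW}. On an admissible $X$, for all $V$ and all null
$W$,
\begin{equation}\label{eq:pic2}
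 \Rm(V,W,\bar V,\bar W)+t^{-1}|\ip VW|^2\geq0.
\end{equation}
Indeed, replace $t^{-1}$ by $\alpha=(t-t_0)^{-1}$ with $t_0>0$, and
replace $\Rm$ by $\Rm+\eta\,\cI$ with $\eta=\eta_0e^{Kt}\varphi$. On
Hermitian orthonormal pairs, the resulting expression $\Phi$ is positive
outside a compact set. By \eqref{eq:pic1}, it is also positive for $t$
near $t_0$. At a first zero, Lemma~\ref{lem:null} and
$\alpha'=-\alpha^2$ give $\Box\Phi\geq(K-C')\eta$, where $C'$ is
independent of $K$ and $\eta_0$. This is impossible for large $K$. Now
let $\eta_0\to0$ and $t_0\to0$.

From now on put $\sigma=1/(2n)$.

\begin{lemma}\label{lem:derivative}
Suppose that $Q\geq1$ and $|\Rm|\leq Q$ on $X\times[t-1/Q,t]$. For every
orthonormal frame at time $t$,
\[
 \Bigl|\sum_{p,q}\nabla_p\nabla_qR_{1p1q}\Bigr|
 \leq C_nQ^{1+\sigma}(\Ric_{11}+1).
\]
\end{lemma}
\begin{proof}
Rescale so that $Q=1$. It suffices to bound the left side by
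$Cw_0^{1-\sigma}$, where $w_0=\Ric_{11}$. Work in a chart of definite
size, where all derivatives of the curvature are bounded. On the bundle
of orthonormal frames over space-time, let $H_j$ be the horizontal vector
fields, and put
\[
 \cA_0=-D_t+\sum H_j^2,\qquad w=\Ric(e_1,e_1),\qquad b=R_{1p1q}.
\]
By \eqref{eq:jacobi} and \eqref{eq:lich}, $|b|\leq w$ and
$\cA_0w\leq Cw$.

Add a variable $\xi\in\R^n$, and let $Z_s$ be the diffusion generated by
$\cA=-D_t+\sum(H_j+\partial_{\xi_j})^2$. Start it at the given frame with
$\xi=0$, and stop it when it leaves a fixed small neighborhood. Then
$\mathbb E\,w(Z_s)\leq Cw_0$. Hence $|\mathbb Ef(Z_s)|\leq Cw_0$ for
$f=b$ and for $f=b\,\xi_p\xi_q$. Let $N=4n$. The probability of stopping
before time $s$ is $O(s^N)$, so repeated use of Dynkin's formula gives
\[
 \mathbb Ef(Z_s)=\sum_{k<N}\frac{s^k}{k!}\cA^kf(Z_0)+O(s^N).
\]
The polynomial on the right is thus bounded by $C(w_0+s_0^N)$ on
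$[0,s_0]$. Its $k$th coefficient is at most $Cs_0^{-k}(w_0+s_0^N)$ in
modulus. Optimizing in $s_0$ gives $|\cA^kf(Z_0)|\leq Cw_0^{1-\sigma}$
for $k=1,2$. At $Z_0$ we have $\cA b=\cA_0b$ and
\[
 \cA^2(b\,\xi_p\xi_q)=4(H_pH_q+H_qH_p)b+4\delta_{pq}\cA_0b.
\]
Since $R_{1p1q}$ is symmetric in $p,q$, this proves the lemma.
\end{proof}

\subsection{A Harnack inequality on short intervals}

\begin{proposition}\label{prop:harnack}
Let $Q\geq Q_0(n)$ and $\theta=Q^{-1/2-\sigma}$. Suppose that
$[t_0-\theta,t_0+\theta]\subset(1/8,1)$ and that $|\Rm|\leq Q$ on $X$
during this interval. Then, for $t_0+\theta/4\leq t\leq t_0+\theta$ and
every real vector $V$,
\begin{equation}\label{eq:harnack}
 \partial_tR+2\ip{\nabla R}V+2\Ric(V,V)+16|V|^2
   +\frac{8R}\theta+\frac{8n}{\theta^2}\geq0.
\end{equation}
\end{proposition}
\begin{proof}
Put $s=t-t_0$. Hamilton's Harnack tensors are
$P_{ijk}=\nabla_i\Ric_{jk}-\nabla_j\Ric_{ik}$ and
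\[
 \cM_{ij}=\nabla_p\nabla_qR_{ipjq}+(\Rm*\Ric)_{ij}+\frac1{2s}\Ric_{ij}.
\]
Define $S$ by $S_{ijkl}=R_{ijkl}$, $S_{ij0k}=P_{ijk}$, and
$S_{0i0j}=\cM_{ij}$, and write $Y=e_0+V$. Suppose that at a given point
\begin{equation}\label{eq:extension}
 \nabla W=0,\quad \Box W=0,\quad
 \nabla V=\Ric+\frac g{2s},\quad \Box V=-\frac Vs.
\end{equation}
Hamilton's identity \cite[Theorem~4.1]{Hamilton}, in the form given in
\cite{BrH}, states that at this point
\begin{equation}\label{eq:hamilton}
 (\Box+2/s)\bigl[S(Y,W,\bar Y,\bar W)\bigr]=\cQ(S)(Y,W,\bar Y,\bar W).
\end{equation}
It holds on every Ricci flow.

For complex $V$ and null $W$, consider
\[
 \Phi=S(Y,W,\bar Y,\bar W)+8|\ip VW|^2+h(W,\bar W)+\eta J,
\]
where
\[
 h=\frac{g+2s\Ric}{\theta s},\qquad
 J=|V\wedge W|^2+\frac Ns|W|^2,\qquad \eta=\eta_0e^{Ks}\varphi,
\]
and $N\geq1$. Adding a multiple of $W$ to $V$ does not change $\Phi$. We
may therefore assume that $|W|=1$ and $|V\wedge W|=|V|$. We claim that
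$\Phi>0$ for $0<s\leq\theta$.

Below, $C'$ may depend on $Q$ and $\varphi$, but not on $N,K,\eta_0$. By
\eqref{eq:pic2},
\[
 \Phi\geq\eta J-C'(1+|V|)+(\theta s)^{-1}.
\]
Thus $\Phi>0$ if $s$ is small, if $|V|$ is large, or if $\eta\geq C'$. If
the claim fails, $\Phi$ has a first zero. Extend $V$ and $W$ from that
point so that \eqref{eq:extension} holds and $W$ stays null; parallel
transport does this for $W$. Then $(\Box+2/s)\Phi\leq0$ at the point.

Write $h_W=h(W,\bar W)$, and similarly for other tensors. Equations
\eqref{eq:lich} and \eqref{eq:extension} give
\begin{align*}
 (\Box+2/s)h_W&=2(\Rm*h)_W+h_W/s,\\
 (\Box+2/s)|\ip VW|^2&=-2|\Ric(W)+W/(2s)|^2
     \geq-C_n(Q\Ric_W+s^{-2}),\\
 (\Box+2/s)(\eta J)&\geq\eta\bigl((K-C')J+(N-C')s^{-2}\bigr).
\end{align*}
Let $S'$ be obtained from $S$ by adding $\eta\,\cI$ to $\Rm$ and
$h+N\eta g/s$ to $\cM$. On $(Y,W,\bar Y,\bar W)$, the definition of $\cQ$
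gives
\[
 \cQ(S)+2(\Rm*h)_W\geq\cQ(S')-C'\eta J.
\]
Lemma~\ref{lem:null} applies to $S'$ with $\tau=1$ and $\alpha=8$. It
gives $\cQ(S')\geq-16(\cM_W+h_W+N\eta/s)$. Choose $N$ and $K$ large
enough that the terms containing $\eta$ have a positive sum. Then
\eqref{eq:hamilton} yields
\[
 h_W/s\leq16(\cM_W+h_W)+C_n(Q\Ric_W+s^{-2}).
\]
By Lemma~\ref{lem:derivative} and \eqref{eq:jacobi},
\[
 \cM_W\leq C_nQ^{1+\sigma}(\Ric_W+1)+\Ric_W/(2s).
\]
Since $s\leq\theta$ and $h_W/s=(\theta s^2)^{-1}+2\Ric_W/(\theta s)$, we
conclude that
\[
 1\leq C_n(Q^{1+\sigma}\theta^2+\theta)=C_n(Q^{-\sigma}+\theta).
\]
This is false for large $Q$, and the claim follows.

Let $\eta_0\to0$, take $V$ real, and sum over
$W=(e_j+\ii e_k)/\sqrt2$, $j<k$. Twice the trace of $S(Y,\cdot,Y,\cdot)$
is $\partial_tR+R/s+2\ip{\nabla R}V+2\Ric(V,V)$. For $s\geq\theta/4$ this
gives \eqref{eq:harnack}.
\end{proof}

\subsection{The interior estimate}

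\begin{proposition}\label{prop:interior}
Let $\beta=2n/(n+1)$. Every admissible $X$ satisfies
\begin{equation}\label{eq:interior}
 |\Rm|\leq C(1-t)^{-\beta}\qquad(1/6\leq t<1).
\end{equation}
\end{proposition}
\begin{proof}
Put $\delta(t)=\min\{t-1/8,1-t\}$, and let $A$ be the supremum of
$\delta^\beta|\Rm|$ on $X\times(1/8,1)$. It is finite. Suppose that it is
large, and choose $(x,t_1)$ where $\delta^\beta|\Rm|\geq A/2$. Put
$Q=2^\beta A\delta(t_1)^{-\beta}$. Then $|\Rm|\leq Q$ for
$|t-t_1|\leq\delta(t_1)/2$, and $R(x,t_1)\geq cQ$. As
$1/\beta=1/2+\sigma$, we have $\theta=\delta(t_1)/(2A^{1/\beta})$. Thus
Proposition~\ref{prop:harnack} applies with $t_0=t_1-\theta/4$. Taking
$V=0$ and decreasing $c$ gives
\[
 R(x,t_1+\xi)\geq cQ\qquad(0\leq\xi\leq\theta/4).
\]

Let $\gamma:[0,1]\to X$ be a $g(t_1)$-geodesic of length at most
$s\leq1$ from $x$ to a point $y$. Integrate \eqref{eq:harnack} along
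$z\mapsto(\gamma(z),t_1+\xi+\theta z/4)$, with $V=2\gamma'/\theta$. This
gives
\[
 e^2R(y,t_1+\xi+\theta/4)\geq cQ-\frac C\theta
  -\frac C\theta\int_0^1\Ric_{t_1+\xi+\theta z/4}(\gamma',\gamma')\,dz.
\]
For fixed $z$, the integral in $\xi$ of the last integrand is at most
$s^2/2$, because $\partial_tg=-2\Ric$. Hence
\[
 \int_{t_1}^{t_1+\theta/2}R(y,t)\,dt\geq cQ\theta-C-Cs^2/\theta.
\]
Take $s=c_1Q^{1/2}\theta=c_1Q^{-\sigma}$ with $c_1$ small. For large $Q$
the right side exceeds two. For almost all $i$, the corresponding
$g_i(t_1)$-ball of radius $s$ therefore loses half of its volume by time
$t_1+\theta/2$. Estimate \eqref{eq:small-ball} now gives
\[
 \tfrac12\leq C\theta s^{-n}\leq CQ^{-\sigma}.
\]
This bounds $Q$, and hence $A$.
\end{proof}

\section{Two-convex functions and the final time}\label{sec:final}

By \eqref{eq:interior}, there is $C_1$ such that $|\Rm|\leq C_1/2$ on
$X\times[1/6,2/3]$ for every admissible $X$. Choose $\kappa\geq1$ so that
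$|\Rm|\leq2C_1$ implies $\nabla^2d\leq\kappa g$ wherever a distance
function $d$ is at least one.

\subsection{The common null planes}
Let $X$ be any limit flow on $(1/6,2/3)$ with
\begin{equation}\label{eq:class}
 |\Rm|\leq C_1,\qquad \inf_XR(\cdot,1/2)=0.
\end{equation}
Let $\cU$ be the set of positive two-convex solutions of $\Box u=0$ that
are defined on $X\times(t',2/3)$ for some $t'<1/2$ and are
$O(e^{2\kappa\rho})$. It is closed under positive linear combinations.

If $\Pi$ is spanned by $e_1,e_2$ and $h$ is symmetric, then
\begin{equation}\label{eq:reaction}
\begin{split}
 \tr_\Pi(\Rm*h)={}&R_{1212}\tr_\Pi h
   +2\sum_{q\geq3}(R_{121q}h_{2q}+R_{212q}h_{1q})\\
  &+\sum_{p,q\geq3}(R_{1p1q}+R_{2p2q})h_{pq}.
\end{split}
\end{equation}
The coefficient matrix in the last sum is nonnegative by
Lemma~\ref{lem:algebra}. If $\Pi$ minimizes $\tr_\Pi h$, then the middle
sum vanishes and $h\geq\frac12(\tr_\Pi h)g$ on $\Pi^\perp$. At such a
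plane,
\begin{equation}\label{eq:min-plane}
 2\tr_\Pi(\Rm*h)\geq(\tr_\Pi\Ric)(\tr_\Pi h).
\end{equation}
By \eqref{eq:lich}, the heat equation therefore preserves two-convexity.

\begin{lemma}\label{lem:busemann}
For every $g(1/2)$-ray $\gamma$ there is $v\in\cU$ with
$v=O(e^{\kappa\rho})$ such that $v(\cdot,1/2)$ is unbounded on $\gamma$.
\end{lemma}
\begin{proof}
At time $1/4$, let $d$ be the distance from a far point, and put
$\nu=\nabla d$. Any plane $\Pi$ has a basis
$e$, $\cos\vartheta\,\nu+\sin\vartheta\,e'$ with $e,e',\nu$ orthonormal.
By \eqref{eq:riccati} and the choice of $\kappa$,
\[
 \tr_\Pi\nabla^2d\leq2/d+\kappa\cos^2\vartheta.
\]
Thus $f=e^{-\kappa d}$ satisfies $\tr_\Pi\nabla^2f\geq-2\kappa f/d$ and
$\nabla^2f\geq-\kappa^2fg$. These inequalities hold on the approximating
manifolds up to $o(1)$, and hence on $X$ in the sense of distributions.

Let $b$ be a subsequential limit of
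$d_{1/4}(\gamma(0),\gamma(l))-d_{1/4}(\cdot,\gamma(l))$ as $l\to\infty$.
Then $e^{\kappa b}$ is two-convex, with Hessian at least
$-\kappa^2e^{\kappa b}g$. Its Riemannian convolution at scale $\delta$
therefore satisfies $\tr_\Pi\nabla^2\geq-C\delta e^{\kappa\rho}$. By
\eqref{eq:min-plane}, this bound persists under the heat equation, with
a larger constant. Letting $\delta\to0$ gives $v\in\cU$ with initial
value $e^{\kappa b}$ and $v=O(e^{\kappa\rho})$.

By \eqref{eq:rho}, $|d_{1/4}-d_{1/2}|\leq C$, so $b(\gamma(l))\geq l-C$.
If $\rho$ is centered at $z$, then $\exp(\kappa b(z)-\kappa\rho-Ct)$ is a
subsolution lying below $v$ at time $1/4$. Hence
$v(z,1/2)\geq ce^{\kappa b(z)}$ for every $z$.
\end{proof}

\begin{lemma}\label{lem:kernel}
Let $\Pi$ be a plane at time $1/2$ such that $\tr_\Pi\nabla^2u=0$ for all
$u\in\cU$. Then $\tr_\Pi\Ric=0$.
\end{lemma}
\begin{proof}
Call such planes null, and let $E$ be their span at each point. We first
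show that $E$ is parallel, using Bony's maximum principle \cite{Bony} as
in \cite{BS}. Let $u\in\cU$ and $h=\nabla^2u$, and regard
$f=h_{11}+h_{22}\geq0$ as a function on the frame bundle. Two-convexity
gives $h\geq-\frac12fg$ on the orthogonal complement of $e_1,e_2$. The
middle sum in \eqref{eq:reaction} is a derivative of $f$ along a smooth
vertical vector field. Hence
\[
 \Bigl(D_t-\sum H_j^2-Z\Bigr)f\geq-Cf
\]
for a smooth vector field $Z$. By Bony's principle, the zero set of $f$
is invariant under the flows of the $H_j$. Thus null planes are preserved
by parallel transport, and $E$ is parallel. The same argument, using
\eqref{eq:jacobi}, shows that $\ker\Ric$ is parallel.

Next let $v$ be given by Lemma~\ref{lem:busemann}. For $1/4<t'<1/2$, the
function $v(\cdot,t')^2$ is two-convex, so its heat evolution belongs to
$\cU$. Letting $t'\uparrow1/2$, we find that on every null plane
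\[
 0=\tr_\Pi\nabla^2(v^2)=2v\tr_\Pi\nabla^2v+2\bigl|dv|_\Pi\bigr|^2.
\]
Therefore $dv$ vanishes on $E$. By Lemma~\ref{lem:busemann}, no ray is
tangent to $E$.

In each chart the metric is a local product with tangent spaces $E$ and
$E^\perp$. The function $R_E=\tr_E\Ric$ is continuous on $X$ and constant
along $E^\perp$. Suppose that $R_E(y)>0$ for some $y$. Since $\ker\Ric$
is parallel, $R_E>0$ everywhere. By \eqref{eq:class}, the closed sets
$\{R_E\leq1/j\}$ are nonempty. Their distances from $y$ tend to infinity,
because $X$ is proper. A shortest geodesic from $y$ to such a set is
orthogonal to $E^\perp$ at its endpoint, by first variation. It is
therefore tangent to $E$ throughout. These geodesics subconverge to a ray
tangent to $E$, which is impossible. Hence $R_E\equiv0$.
\end{proof}

\begin{proposition}\label{prop:potential}
For each $r_0$ there is $C_2=C_2(n,\Lambda,r_0)$ with the following
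property. Let $X$ be admissible, and center $\rho$ at any $x\in X$. At
time $1/2$ there is a compactly supported function $u$, with $C^{2,1}$
norm at most $C_2$, such that on all planes
\begin{equation}\label{eq:potential}
 \tr_\Pi(\nabla^2u-\Ric)\geq-\tfrac14-e^{3\kappa(\rho-r_0)}.
\end{equation}
\end{proposition}
\begin{proof}
First fix a pointed limit flow satisfying \eqref{eq:class}. Choose $r_1$,
depending only on $n,C_1,r_0$, so that
$\tr_\Pi\Ric\leq\frac12e^{3\kappa(\rho-r_0)}$ for $\rho\geq r_1$. The
planes over $\{\rho\leq r_1\}$ with $\tr_\Pi\Ric\geq1/8$ form a compact
set. By Lemma~\ref{lem:kernel}, a positive combination $u$ of finitely
many members of $\cU$ satisfies $\tr_\Pi\nabla^2u\geq\tr_\Pi\Ric$ on this
set. The derivatives of $u$ are $O(e^{2\kappa\rho})$. Cutting it off at a
sufficiently large radius therefore gives a smooth compactly supported
function that satisfies \eqref{eq:potential} with $1/8$ in place of
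$1/4$.

Suppose now that for each large $j$ there is an admissible $(X^j,x^j)$
for which the proposition fails with $C_2=j$. Choose one member of the
sequence defining $X^j$ with the following properties on the ball of
radius $j$ about its base point. For $1/6\leq t\leq2/3$, we have
$|\Rm|\leq C_1$ and $\Rm+\cI/j$ is weakly PIC1. At time $1/2$,
\eqref{eq:inf} holds at the base point, with twice the constant, for the
integers $C\leq r\leq j$. Finally, no function supported in the ball,
with $C^3$ norm at most $j$, satisfies \eqref{eq:potential} there. Almost
every member has these properties.

The chosen members have a limit flow satisfying \eqref{eq:class}. The
function constructed on it above is a limit of functions with uniformly
bounded supports and $C^3$ norms. These satisfy \eqref{eq:potential} for
almost all $j$, contrary to our choice.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:apriori}}
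Let $X$ be admissible, and let $Q_*$ be the supremum of $|\Rm|$ on
$X\times[1/2,1)$. It is at most $2a$. We must bound it independently of
$a$.

Center $\rho$ at an arbitrary $x\in X$. By \eqref{eq:interior}, there is
$q_0\geq3\kappa$ such that $|\Rm|\leq q^2$ for
$q(t)=q_0(1-t)^{-\beta/2}$. Since $\beta<2$, we may define
\[
 r(t)=1+2K\int_t^1q,\qquad \psi=q(t)(\rho-r(t)),\qquad \phi=e^\psi.
\]
For large $K$, \eqref{eq:rho} gives, in the sense of upper barriers,
\begin{equation}\label{eq:barrier}
 \Box\phi-R\phi
 \geq\Bigl(\frac{\beta\psi}{2(1-t)}+Kq^2\Bigr)e^\psi
 \geq-\frac{e^{-K(1-t)^{1-\beta}}}{1-t}\geq-\frac12.
\end{equation}
The second inequality follows by minimizing over $\psi\in\R$, and the
third uses $\beta>1$. Fix such a $K=K(n,\Lambda)$, and put
$r_0=r(1/2)+1$. At time $1/2$ we then have
$e^{3\kappa(\rho-r_0)}\leq\phi+1/8$.

Evolve the function $u$ of Proposition~\ref{prop:potential} by the heat
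equation, and set
\[
 k=g+(2t-1)\Ric,\qquad h=\nabla^2u-\Ric+\frac t2k.
\]
By \eqref{eq:lich}, $\Box h=2\Rm*h+k/2$. The quantity $\tr_\Pi h+\phi$ is
positive at time $1/2$ by \eqref{eq:potential}. On compact time intervals
it is positive outside a compact set. At a first zero,
\eqref{eq:min-plane} and \eqref{eq:barrier} would give
\[
 0\geq\Box(\tr_\Pi h+\phi)\geq-R\phi+\tfrac12\tr_\Pi k+\Box\phi
 \geq\tfrac12.
\]
Thus it stays positive. Since $\phi(x,t)\leq1$, we have $\tr h\geq-n/2$
at $x$. As $t(2t-1)\leq1$, this implies
\begin{equation}\label{eq:R-laplace}
 R(x,t)\leq2\Delta u(x,t)+2n\qquad(1/2\leq t<1).
\end{equation}

On the other hand, $\Box|\nabla u|^2=-2|\nabla^2u|^2$ and
$\Box|\nabla^2u|^2\leq C_nQ_*|\nabla^2u|^2$. The maximum principle for
$|\nabla^2u|^2+C_nQ_*|\nabla u|^2$ gives $|\nabla^2u|^2\leq C(1+Q_*)$.
Since $x$ was arbitrary, \eqref{eq:R-laplace} and
Lemma~\ref{lem:algebra} yield
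\[
 Q_*\leq C(1+Q_*)^{1/2}.
\]
Hence $Q_*\leq C(n,\Lambda)$, as required.\qed

\section{Proof of the main theorem}\label{sec:proof}

\begin{proposition}\label{prop:flow}
Let $(M,g)$ be complete, noncompact, and weakly PIC1, and assume
\eqref{eq:average}. Then there is a complete weakly PIC1 Ricci flow on
$M\times[0,\infty)$ that starts from $g$ and satisfies
\eqref{eq:typeIII}. If $M$ is simply connected, then $g$ has Euclidean
volume growth.
\end{proposition}
\begin{proof}
We use the extension procedure of \cite{Hochard,ST2}. Fix $p$ and a large
$r_1$. By (F2), for some $t_1>0$ there is a flow on
$B_0(p,r_1)\times[0,t_1]$ with $|\Rm|\leq C_0/t$. Suppose that we have
such a flow on $B_0(p,r_k)\times[0,t_k]$. Apply (F2) at time $t_k$ with
$\varrho^2=t_k/C_0$. By (F1), the flow extends on
$B_0(p,r_k-C\sqrt{t_k})$ to time $t_{k+1}=(1+c_n/C_0)t_k$. The extension
satisfies $|\Rm|\leq a/t$, where $a$ depends only on $n$ and $C_0$.

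The hypotheses of Proposition~\ref{prop:apriori} are scale invariant, and
its proof allows the initial metric to vary along the sequence. Thus $L$
depends only on $n,\Lambda,a$. Applied at each time in $[t_k,t_{k+1}]$,
the proposition restores the bound $C_0/t$ on $B_0(p,r_{k+1})$, where
$r_{k+1}=r_k-C'\sqrt{t_k}$. The times $t_k$ grow geometrically, so
$r_1-r_k\leq C''\sqrt{t_k}$. We obtain a flow on
$B_0(p,r_1/2)\times[0,cr_1^2]$ with $|\Rm|\leq C_0/t$.

Let $r_1\to\infty$. Chen's local estimate \cite{Chen} and Shi's estimates
give a subsequence that converges smoothly on compact subsets of
$M\times[0,\infty)$. The limit is complete by (F1), and weakly PIC1 by
(F3) after rescaling.

Now suppose that $M$ is simply connected. We use a lifting argument in
the spirit of \cite{DLSST}. Choose $c>0$ so that $2c\sqrt t$ is less than
the conjugate radius of $g(t)$. Let $\gamma$ be a loop at $p$ of
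$g(t_0)$-length less than $c\sqrt{t_0}$. Its length is nonincreasing in
$t$. For $t\geq t_0$, it therefore lifts under $\exp_p^{g(t)}$ to a curve
starting at the origin. The endpoint of the lift is continuous in $t$ and
is mapped to $p$. Hence the set of times at which the lift is closed is
open and closed in $[t_0,\infty)$. For large $t$, all loops in a fixed
null-homotopy of $\gamma$ are shorter than $c\sqrt t$, so the lift is
closed. It is thus closed at time $t_0$, and $\gamma$ is not a nontrivial
$g(t_0)$-geodesic loop. It follows that the injectivity radius of $g(t)$
at $p$ is at least $c\sqrt t/2$. By \eqref{eq:typeIII},
\begin{equation}\label{eq:noncollapse}
 |B_t(p,\sqrt t)|_t\geq c't^{n/2}.
\end{equation}
Volumes decrease in time, and $B_t(p,\sqrt t)\subset B_0(p,C\sqrt t)$ by
(F1). So $g$ has Euclidean volume growth.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
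Suppose that $M$ is neither compact nor flat. Its universal cover has the
same properties, so we may assume that $M$ is simply connected. By
Lemma~\ref{lem:algebra} and \eqref{eq:pinching}, $\Ric(p)>0$ at some
point $p$. Proposition~\ref{prop:average} gives \eqref{eq:average}.
Proposition~\ref{prop:flow} gives the flow $g(t)$ and Euclidean volume
growth. Therefore \eqref{eq:little-o} holds.

Put $m(r,t)=\int_{B_0(p,r)}R\,d\mu_t$, and let $\tau>0$ be small. For
$t\leq\tau r^2$, (F1) and \eqref{eq:mass} give
\[
 m(r,t)\leq m(2r,0)+\frac{C_n}{r^2}\int_0^tm(2r,s)\,ds.
\]
The integral is at most $|B_0(p,2r)|_0$, so
\[
 \bar m=\limsup_{r\to\infty}\ \sup_{t\leq\tau r^2}r^{2-n}m(r,t)
\]
is finite. The same inequality and \eqref{eq:little-o} give
$\bar m\leq C_n\tau\bar m$. Hence $\bar m=0$ if $\tau$ is small.

For $t=\tau r^2$ we have $B_t(p,\sqrt t)\subset B_0(p,r)$. By
\eqref{eq:noncollapse}, the average of $tR$ over $B_t(p,\sqrt t)$ tends
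to zero. Shi's estimate $|\nabla R|\leq Ct^{-3/2}$ and volume comparison
then give $tR(p,t)\to0$. This contradicts Theorem~\ref{thm:DLSST}.
\end{proof}

\begin{remark}\label{rem:dimension}
The assumption $n\geq5$ enters only through \eqref{eq:five}. That
inequality can fail when $n=4$, and our argument leaves this dimension
open. For $n=3$, the statement of Theorem~\ref{thm:main} is the theorem
of \cite{Lott,DSS,LT3}.
\end{remark}

\end{document}
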